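\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Completeness at Calabi--Yau degenerations]{Completeness of the Weil--Petersson metric at Calabi--Yau degenerations with several parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Wang's conjecture on degenerations of Calabi--Yau manifolds over a base of any dimension: a boundary point is at finite Weil--Petersson distance if and only if the monodromy logarithms all annihilate the limit of the holomorphic volume form. At the other boundary points we bound the growth of the distance with optimal constants, and for threefolds we find its leading term. We also answer a question of Cort\'es, Nardmann and Suhr on the completeness of level sets of homogeneous polynomials.
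\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines which degenerations of Calabi--Yau manifolds can be reached by a path of finite Weil--Petersson length, when the degeneration depends on several parameters.

\subsection*{Examples and statement of the problem}
Consider a polarized variation of Hodge structure of weight $n$ over the punctured polydisc $(\Delta^*)^k$, with Hodge types $(n,0),\dots,(0,n)$, with $h^{n,0}=1$, and with unipotent monodromies $e^{N_1},\dots,e^{N_k}$. Up to a finite cover, this is the local picture of a family of polarized Calabi--Yau $n$-folds near a normal crossing boundary. We allow some $N_j$ to vanish, which accounts for unpunctured factors.

Write the coordinates as $s_j=e^{2\pi it_j}$, with $t=x+iy$. By Schmid's nilpotent orbit theorem, $H^{n,0}$ is spanned near the origin by
\[
\Omega=e^{t\cdot N}a(s),\qquad t\cdot N=\textstyle\sum_j t_jN_j,
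\]
where $a(s)$ is holomorphic and $a:=a(0)\neq0$. The \emph{Weil--Petersson metric}, which we allow to be degenerate, is
\[
|\xi|^2=-\partial_\xi\bar\partial_\xi\log\|\Omega\|^2 .
\]
The origin is \emph{at finite distance} if some piecewise $C^1$ path converging to it has finite length. Otherwise we say that the metric is \emph{complete at the origin}.

For an elliptic curve acquiring a node, the metric is $|dt|^2/4y^2$, which is complete at the origin. A threefold acquiring a node is instead at finite distance \cite{CGH}. Wang \cite{Wang} explained both examples by proving that, for $k=1$, the distance is finite exactly when $N_1a=0$. He conjectured that the criterion holds for every $k$; see \cite{Lee}.

\begin{conj}[Wang]
The origin is at finite distance if and only if $N_ja=0$ for all $j$.
\end{conj}

The ``if'' part follows from the case $k=1$. Lee \cite{Lee} proved the converse outside a subset of codimension two. For threefolds he also treated points on two boundary divisors, either along special slices or for the metric defined by the dominant term of the potential. The same question arises in work on the distance conjecture of Ooguri and Vafa \cite{OV,GPV,GLP}. To our knowledge it has remained open even for threefolds with $k=2$.

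The difficulty is that the model metric, obtained by replacing $a(s)$ with $a$, can be very degenerate. For example, if the model for $\|\Omega\|^2$ is $(y_1+y_2)^3-y_1^3$ and $y_1\ll y_2$, then $\partial_{t_1}-\partial_{t_2}$ has square length of order $y_1/y_2^3$. This can be much smaller than an error of size $e^{-2\pi y_1}$, and an arbitrary path may follow such directions for a long time.

\subsection*{Main results}
Our first result settles the conjecture.

\begin{thmx}[Finite distance criterion]\label{A}
For all $n$ and $k$, the origin is at finite Weil--Petersson distance if and only if $N_ja=0$ for all $j$.
\end{thmx}

It follows that the boundary points at infinite distance form a union of components of the boundary divisor (Corollary \ref{divisor}).

We next measure how fast the distance grows. For $J\subset\{1,\dots,k\}$, let $d(J)$ be the largest degree of a monomial in the $N_j$, $j\in J$, which does not annihilate $a$. Put $d=d(\{1,\dots,k\})$, so that $d\le n$, and define
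\[
\Lambda_r=\max_{J:\,d(J)\ge r}\ \min_{j\in J}\ \log y_j\qquad(1\le r\le d).
\]
If $y_1\ge\dots\ge y_k$, the list $\Lambda_1\ge\dots\ge\Lambda_d$ consists of the numbers $\log y_j$, each repeated $d(\{1,\dots,j\})-d(\{1,\dots,j-1\})$ times. Let $|\Lambda|$ be its Euclidean norm. Finally, let $U_A$ be the punctured polydisc on which all $y_j\ge A$, and let $\dist_A(s)$ be the distance inside $U_A$ from a fixed base point to $s$.

\begin{thmx}[Growth of the distance]\label{B}
Suppose $d\geq1$. For every $\epsilon>0$ and every sufficiently large $A$, there is a constant $C$ such that on $U_A$
\[
\frac{1-\epsilon}{2\sqrt d}\,(\Lambda_1+\dots+\Lambda_d)-C\ \le\ \dist_A\ \le\ \frac{1+\epsilon}{2}\,|\Lambda|+C .
\]
Moreover $\log\|\Omega\|^2=\Lambda_1+\dots+\Lambda_d+O(1)$.
\end{thmx}

To leading order, the distance therefore lies between $d^{-1/2}\log\|\Omega\|$ and $\log\|\Omega\|$. A product of $d$ elliptic curves shows that both constants are optimal. Equivalently, $1/\|\Omega\|$ decays exponentially in the distance, at a rate between $1$ and $\sqrt d$, however the origin is approached. When $d\le3$ we prove that the upper bound is the true leading term.

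\begin{thmx}[Distance formula for threefolds]\label{C}
Suppose $1\le d\le3$, as is the case at every infinite distance point of a family of Calabi--Yau threefolds. For every $\epsilon>0$ and every sufficiently large $A$, there is a constant $C$ such that on $U_A$
\[
\big|\dist_A-\tfrac12|\Lambda|\big|\le\epsilon|\Lambda|+C .
\]
\end{thmx}

We expect the same formula for $d\ge4$, but we do not prove it; see Remark \ref{higher}.

The model metric is the Hessian metric of $-\log p$ for a polynomial $p$, and one can ask about completeness for polynomials which do not come from Hodge theory. Our last result was proved in degree three by Cort\'es, Nardmann and Suhr \cite{CNS}. They obtained it in higher degree under a regularity condition at the boundary, and posed the general case as an open problem.

\begin{thmx}[Polynomial level sets]\label{D}
Let $p$ be a real homogeneous polynomial of degree at least two. Let $H$ be a connected component of $\{p=1\}$ on which $-\nabla^2p$ restricts to a Riemannian metric. Then this metric is complete.
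\end{thmx}

\subsection*{Completeness criterion: ``finding a null coordinate''}
Our strategy comes from the work of Bonsante, Seppi and Smillie \cite{BSS} on convex spacelike surfaces in Minkowski space. They attach a null vector $\theta$ to each finite-length escape to infinity, and decide completeness in that direction through the linear coordinate $\langle\cdot,\theta\rangle$. Convexity makes this coordinate monotone, and surfaces with a one-parameter symmetry group serve as comparison models.

The line $H^{n,0}$ also moves along a spacelike submanifold, in the projective space of an indefinite Hermitian form $h$. This submanifold is not a convex hypersurface, so the theorems of \cite{BSS} do not apply to it, but their scheme does. When $d\geq1$, the origin determines a null vector $\theta$, proportional to $(N_1+\dots+N_k)^da$. The coordinate $|h(\Omega,\theta)|/\|\Omega\|$ tends to zero at the origin, and we prove that its logarithm is Lipschitz for the Weil--Petersson metric.

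The Lipschitz constant is controlled by the angle between $\theta$ and $H^{n,0}$. This angle involves no derivative of the period map, so it is stable under exponentially small errors. A monotonicity lemma, again a consequence of convexity, reduces its computation to homogeneous models.

The relation between the gradient of a normalized period and the Hodge norm is standard in special geometry. The corresponding ``charge-to-mass ratios'' were computed in \cite{GV,BGH} within the $\mathfrak{sl}_2$-approximation in growth sectors. What is needed here is an estimate for the exact metric on a full neighbourhood of the origin.

\subsection*{Distance estimates: ``finding gaps''}
When a group of coordinates $y_j$ is much larger than the others, the period map is close to a homogeneous model in the direction which rescales that group. This gives the upper bound in Theorem \ref{B}. For Theorem \ref{C} we attach a further coordinate to each such gap, and combine these coordinates into one Lipschitz function. Theorem \ref{D} is closer to the ``long segments'' argument of \cite{BSS}: a short path that travels far produces, in a limit, a segment on which $\log p$ is affine and nonconstant.

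\subsection*{Organization of the paper}
Section \ref{prel} collects the results from Hodge theory that we use. Section \ref{null} constructs the null coordinate. Theorems \ref{A}, \ref{B}, \ref{C} and \ref{D} are proved in Sections \ref{secA}, \ref{secB}, \ref{secC} and \ref{secD} respectively.

\section{Preliminaries}\label{prel}

\subsection{Hodge norms and the Weil--Petersson metric}
Let $V$ be the complex vector space of multivalued flat sections, $Q$ the polarization, and $h(u,v)=i^nQ(u,\bar v)$. Let $D$ be the period domain and $\Phi(t)\in D$ the period map. The real isometry group $G$ of $Q$ acts transitively on $D$. If $N$ belongs to its Lie algebra $\mathfrak g$, then $iN$ is self-adjoint for $h$.

At a point of $D$ the Hodge decomposition is $h$-orthogonal, and the \emph{Hodge product} $\langle\cdot,\cdot\rangle$ equals $(-1)^qh$ on $H^{n-q,q}$. We write $\|\cdot\|$ for the associated norms on $V$ and on $\mathrm{End}(V)$. We write $v^{(1)}$ for the component of $v$ in $H^{n-1,1}$.

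\begin{remark}\label{asym}
Call two sequences in $D$ \emph{asymptotic} if their distance, for a $G$-invariant metric, tends to zero. By homogeneity, the ratio of their Hodge norms then tends to $1$, their Hodge projections differ by $o(1)$, and unit generators of $H^{n,0}$ can be chosen to differ by $o(1)$. For the same reason, if $B_\nu\in\mathfrak g_\C$ has Hodge norm $o(1)$ at $F_\nu\in D$, then $e^{B_\nu}F_\nu$ eventually lies in $D$ and is asymptotic to $F_\nu$.
\end{remark}

We identify a real tangent vector with its $(1,0)$-part $\xi$, so that a real function $f$ has derivative $Df(\xi)=2\operatorname{Re}\partial_\xi f$. Put $X=\Omega/\|\Omega\|$. By Griffiths transversality,
\[
\partial_\xi\Omega=\|\Omega\|\,(c_\xi X+\eta_\xi),\qquad c_\xi\in\C,\quad \eta_\xi\in H^{n-1,1},
\]
and therefore
\begin{equation}\label{wp}
|\xi|^2=\frac{|h(\partial_\xi\Omega,\Omega)|^2}{h(\Omega,\Omega)^2}-\frac{h(\partial_\xi\Omega,\partial_\xi\Omega)}{h(\Omega,\Omega)}=\|\eta_\xi\|^2 .
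\end{equation}
The Schwarz lemma for period maps \cite[\S3]{Sch} shows that the vectors $y_j\partial_{t_j}$ have bounded length.

\begin{lemma}\label{grad}
Let $T\in\mathrm{End}(V)$ be self-adjoint for $h$, and let $f=h(TX,X)$. Where $f\ne0$,
\[
\partial_\xi(-\log|f|)=\big\langle\eta_\xi,(TX)^{(1)}/f\big\rangle .
\]
\end{lemma}
\begin{proof}
The function $f=h(T\Omega,\Omega)/h(\Omega,\Omega)$ is real, and
\[
\partial_\xi f=h(T(c_\xi X+\eta_\xi),X)-c_\xi f=h(\eta_\xi,TX)=-\langle\eta_\xi,(TX)^{(1)}\rangle.\qedhere
\]
\end{proof}

\subsection{Nilpotent orbits}
For a nonempty set $J$ of indices, write $t_J\cdot N=\sum_{j\in J}t_jN_j$, and let $C_J$ be the cone of the elements $y_J\cdot N$ with all $y_j>0$. A filtration $F'$ in the compact dual of $D$ is a \emph{$J$-orbit} if $N_jF'^p\subset F'^{p-1}$ for $j\in J$, and $e^{t_J\cdot N}F'\in D$ whenever the $y_j$ are large. We use the following results.

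\begin{enumerate}
\item[(H1)] The map $e^{-t\cdot N}\Phi(t)$ extends holomorphically to $\Delta^k$, and its value $F$ at the origin is a $\{1,\dots,k\}$-orbit. For large $y$, the distance in $D$ between $\Phi(t)$ and $e^{t\cdot N}F$ is at most $C\sum_jy_j^\beta e^{-2\pi y_j}$, for some constants $C,\beta$. See \cite[(4.12)]{Sch} and, for this form of the estimate, \cite[(1.15)]{CKS}.

\item[(H2)] Let $F'$ be a $J$-orbit. All $N\in C_J$ have the same weight filtration $W$, centred at $n$, and $(W,F')$ is a mixed Hodge structure polarized by each of them \cite{Sch,CK}. In Deligne's decomposition $V=\bigoplus_{0\le p,q\le n}I^{p,q}$, one has $N_jI^{p,q}\subset I^{p-1,q-1}$ for $j\in J$. If $N\in C_J$ and $p+q=n+l\ge n$, then $N^l:I^{p,q}\to I^{p-l,q-l}$ is an isomorphism.

\item[(H3)] Call $F'$ \emph{split} if $\overline{I^{p,q}}=I^{q,p}$ for all $p,q$. For every $J$-orbit $F'$ there is $\delta\in\mathfrak g$, commuting with $N_j$ for $j\in J$ and satisfying $\delta W_l\subset W_{l-2}$, such that $e^{-i\delta}F'$ is a split $J$-orbit. Both $\delta$ and the spaces $I^{p,q}$ depend continuously on $F'$ \cite[\S2]{CKS}.

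\item[(H4)] If $F'$ is split, the operator $Y$ equal to $p+q-n$ on $I^{p,q}$ belongs to $\mathfrak g$. For every $N\in C_J$, the map $\tau\mapsto e^{\tau N}F'$ sends the whole upper half-plane into $D$. This variation is an orthogonal sum of symmetric powers of the standard variation of weight one, each tensored with a constant complex Hodge structure of rank one \cite[(3.12)]{CKS}, \cite[\S6]{Sch}.

\item[(H5)] Let $F'$ be a $J$-orbit and $j\in J$. The mixed Hodge substructure $N_jV$, with weights centred at $n-1$ and with the form $(N_ju,N_jv)\mapsto\pm Q(u,N_jv)$, is polarized by every $N\in C_J$. This is the descent lemma of \cite{CKS2}. It is used only for Theorem \ref{C}.
\end{enumerate}

We fix $A_0\geq1$ such that $e^{t\cdot N}F\in D$ whenever all $y_j\ge A_0$. For each $J$, the filtration
\[
F_J=\exp\big(iA_0\textstyle\sum_{j\notin J}N_j\big)F
\]
is then a $J$-orbit.

\begin{lemma}\label{line}
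Let $F'=gF$ be a $J$-orbit, where $g$ conjugates each $N_j$, $j\in J$, to a nonzero multiple of itself. Then $F'^n=I^{n,d(J)}$. Moreover, the monomials of degree $d(J)$ in the $N_j$, $j\in J$, send $a$ to vectors which span a line $\ell_J$.
\end{lemma}
\begin{proof}
The line $F'^n=\C ga$ equals $I^{n,m}$ for some $m$. By (H2), $N^mga\neq0$ for $N\in C_J$, while monomials of degree $m+1$ send $ga$ into $I^{n-m-1,-1}=0$. A monomial annihilates $ga$ exactly when it annihilates $a$, so $m=d(J)$. For the second statement take $F'=F_J$, and note that $I^{n-m,0}\cong I^{n,m}$ is a line.
\end{proof}

In particular, if $J\subset J'$ and $d(J)=d(J')$, then $\ell_J=\ell_{J'}$.

\subsection{Examples}
The following homogeneous variations are our comparison models.

\begin{example}\label{model}
Let $F'$ be a split $J$-orbit with $F'^n=I^{n,m}$. Take $N\in C_J$, put $M=2iN$, and let $X$ be a unit generator of $H^{n,0}$ at the point $e^{iN}F'$. Then $\|M\|$ is bounded in terms of $\dim V$ only, and
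\[
h(e^{\sigma M}X,X)=(1+\sigma)^m,\qquad (M^mX)^{(1)}=m!\,(MX)^{(1)}.
\]
Indeed, in the standard variation of weight one we have $M^2=0$ and $MX=X+Z$, with $Z$ a unit vector of type $(0,1)$. In its $m$-th tensor power,
\[
e^{\sigma M}X^{\otimes m}=((1+\sigma)X+\sigma Z)^{\otimes m}.
\]
The claims follow from this formula and (H4).
\end{example}

\section{The null direction of a degeneration}\label{null}

The main result of this section is Proposition \ref{coord}, which gives the Lipschitz bound for the null coordinate.

\subsection{Monotonicity}
The next lemma plays the role that concavity along geodesics plays in \cite{BSS}.

\begin{lemma}\label{mono}
Let $F'$ be a $J$-orbit with $e^{t_J\cdot N}F'\in D$ whenever all $y_j\ge A$. Let $v$ be a vector annihilated by the $N_j$, $j\in J$, or an endomorphism commuting with them. On this region, the norm of $v$ at $e^{t_J\cdot N}F'$ is independent of $x$ and non-increasing in each $y_j$.
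\end{lemma}
\begin{proof}
The group $e^{x_J\cdot N}\subset G$ fixes $v$, which gives the first claim. Now vary a single $t_j$. The square norm of a flat section of a polarized variation is subharmonic: the Hodge metric is a harmonic map to the symmetric space of Hermitian metrics, on which the square norm of a fixed vector is convex. Hence $\|v\|^2$ is convex in $y_j$. It is bounded as $y_j\to\infty$, because $v$ is invariant under the monodromy \cite[(6.7)]{Sch}. A bounded convex function on $[A,\infty)$ is non-increasing.
\end{proof}

\subsection{Comparison with split orbits}
The induction below is a simple form of the one in the $\mathrm{SL}_2$-orbit theorem of \cite{CKS}. Lemma \ref{mono} provides the uniformity.

\begin{lemma}\label{split}
Let $\emptyset\ne J\subset S$, and let $F_\nu$ be $S$-orbits converging to an $S$-orbit. Let $y=y^\nu\in\R^S$ be a sequence whose coordinates tend to $+\infty$, with $y_j/y_l\to\infty$ for $j\in J$ and $l\in S\setminus J$. Along a subsequence, $e^{iy_S\cdot N}F_\nu$ is asymptotic to $e^{iy_J\cdot N}F'_\nu$, where $F'_\nu=g_\nu F_\nu$ is a split $J$-orbit and $g_\nu$ conjugates each $N_j$, $j\in J$, to a positive multiple of itself.
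\end{lemma}
\begin{proof}
Let $\hat F_\nu=e^{-i\delta_\nu}F_\nu$ be as in (H3), and let $Y_\nu$ be its grading. The sequences $\delta_\nu$, $\hat F_\nu$ and $Y_\nu$ converge. Put $\tau=\min_Sy_j$ and $\gamma_\nu=\tau^{Y_\nu/2}\in G$. Then $\gamma_\nu$ fixes $\hat F_\nu$ and conjugates $N_j$ to $N_j/\tau$ for $j\in S$. Since $\delta_\nu$ lowers weights by at least two, $\gamma_\nu\delta_\nu\gamma_\nu^{-1}=O(1/\tau)$.

Let $N_S=\sum_SN_j$. The points $\gamma_\nu e^{i\tau N_S}\hat F_\nu=e^{iN_S}\hat F_\nu$ converge in $D$, so $\delta_\nu$ has norm $O(1/\tau)$ at $e^{i\tau N_S}\hat F_\nu$. By Lemma \ref{mono}, it also has norm $O(1/\tau)$ at $e^{iy_S\cdot N}\hat F_\nu$. By Remark \ref{asym}, this last sequence is asymptotic to
\[
e^{i\delta_\nu}e^{iy_S\cdot N}\hat F_\nu=e^{iy_S\cdot N}F_\nu .
\]
This proves the lemma when $J=S$.

Otherwise we use induction on $|S|$. Pass to a subsequence on which each $y_j/\tau$ converges in $[1,\infty]$, and let $S'$ be the set where the limit is infinite. Then $J\subset S'\subsetneq S$, and
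\[
\gamma_\nu e^{iy_S\cdot N}\hat F_\nu=e^{i(y/\tau)_{S'}\cdot N}F''_\nu,\qquad F''_\nu=e^{i(y/\tau)_{S\setminus S'}\cdot N}\hat F_\nu .
\]
By (H4), the $F''_\nu$ are $S'$-orbits converging to an $S'$-orbit. Apply the inductive hypothesis to $F''_\nu$ and $y/\tau$, and transport the result by $\gamma_\nu^{-1}$. This element is real and rescales the $N_j$, so it preserves the class of split $J$-orbits.
\end{proof}

\begin{defi}
Along a sequence $s\to0$, a nonempty set $J$ is a \emph{gap} if $y_j/y_l\to\infty$ for all $j\in J$ and $l\notin J$. We write $M_J=2i\,y_J\cdot N$.
\end{defi}

The full set $\{1,\dots,k\}$ is always a gap, and any two gaps of the same sequence are nested.

\begin{prop}\label{gap}
Let $J$ be a gap of a sequence $s\to0$, and let $m=d(J)$. Equip $V$ with the Hodge structure $\Phi(t)$, or with $e^{t\cdot N}F$. Let $X$ be a unit generator of $H^{n,0}$, and put $v_J=(M_JX)^{(1)}$. Then
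\[
\|M_J\|=O(1),\qquad h(e^{\sigma M_J}X,X)\to(1+\sigma)^m,\qquad (M_J^mX)^{(1)}=m!\,v_J+o(1),
\]
where the limit is one of polynomials in $\sigma$.
\end{prop}
\begin{proof}
It suffices to argue along subsequences. The element $e^{-x\cdot N}\in G$ commutes with $M_J$. After applying it, both Hodge structures are asymptotic to $e^{iy_J\cdot N}F'_\nu$, by (H1) and Lemma \ref{split}. At that point the statements hold without error, by Lemma \ref{line} and Example \ref{model}. Remark \ref{asym} transfers them to the two given structures.
\end{proof}

\subsection{The null coordinate}
Put $L=2i\sum_jN_j$ and $\theta=L^da\ne0$. Every $N_j$ annihilates $\theta$, and $h(\theta,\theta)=0$ if $d\ge1$. Write $M=2i\,y\cdot N$. By Lemma \ref{line}, there is a homogeneous polynomial $P$ of degree $d$ with
\begin{equation}\label{P}
M^da=P(y)\,\theta .
\end{equation}
We also put $\Omega_0=e^{t\cdot N}a$ and $p(y)=h(\Omega_0,\Omega_0)=h(e^{M}a,a)$.

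\begin{prop}\label{coord}
We have $h(\theta,a)\ne0$. Multiply $a(s)$ by a holomorphic function equal to $1$ at the origin so that $h(a(s),\theta)$ is constant, and let $\kappa=\log\|\Omega\|^2$. Then, as $s\to0$:
\begin{enumerate}
\item $\|\Omega\|^2\sim p(y)\sim P(y)h(\theta,a)/d!$, and $\|\theta\|\,\|\Omega\|$ is bounded above and below by positive constants;
\item $\kappa\ge d\log\min_jy_j-O(1)$;
\item $|D\kappa(\xi)|\le(2\sqrt d+o(1))\,|\xi|$, uniformly in $\xi$.
\end{enumerate}
\end{prop}
\begin{proof}
We apply Proposition \ref{gap} to the full set of indices, and write $v=(MX)^{(1)}$. Let $X_0$ be a unit multiple of $\Omega_0$ with $X_0=X+o(1)$. By \eqref{P} we have $M^d\Omega_0=P(y)\theta$. Since $h(\theta,\Omega_0)=h(\theta,a)$, this gives
\[
P(y)\,h(\theta,a)/p(y)=h(M^dX_0,X_0)\to d!\,.
\]
Thus $h(\theta,a)\neq0$, and after the normalization $h(\theta,\Omega)=h(\theta,a)$.

The vector $\theta$ is a multiple of $M^dX_0$, and $M^dX_0=M^dX+o(1)$ because $M$ is bounded. Hence
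\begin{equation}\label{angle}
\frac{\theta}{h(\theta,X)}=\frac{M^dX}{d!}+o(1).
\end{equation}
The right side has norm bounded above and below, and $|h(\theta,X)|=|h(\theta,a)|/\|\Omega\|$. This bounds $\|\theta\|\,\|\Omega\|$. Pairing \eqref{angle} with $X_0$ gives $h(\theta,X_0)/h(\theta,X)\to1$, and hence $\|\Omega\|^2\sim p(y)$. This proves (1).

Let $\tau=\min_jy_j$. By Lemma \ref{mono}, the square norm of $\theta$ at $e^{t\cdot N}F$ is at most its value for $y=(\tau,\dots,\tau)$. By (1) the latter is $O(\tau^{-d})$, and (2) follows.

Finally, $\kappa$ differs from $-\log|h(X,\theta)|^2$ by a constant. Apply Lemma \ref{grad} to $T=h(\cdot,\theta)\theta$, for which $TX/f=\theta/h(\theta,X)$. By \eqref{angle} and Proposition \ref{gap},
\[
\partial_\xi\kappa=\langle\eta_\xi,v+o(1)\rangle .
\]
At $e^{t\cdot N}F$, the vector $MX_0$ has components of types $(n,0)$ and $(n-1,1)$ only. Therefore
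\[
\|v\|^2=h(MX_0,X_0)^2-h(M^2X_0,X_0)+o(1)\to d^2-d(d-1)=d .
\]
Together with \eqref{wp}, this proves (3).
\end{proof}

We keep this normalization of $\Omega$ from now on. It changes $\log\|\Omega\|^2$ by a bounded amount.

\section{Completeness I: the finite distance criterion}\label{secA}

\subsection{Proof of Theorem \ref{A}}
The condition that all $N_ja$ vanish is the condition $d=0$.

\begin{proof}[Proof of Theorem \ref{A}]
Suppose $d\ge1$, and consider a path converging to the origin. By Proposition \ref{coord}(2), $\kappa$ tends to infinity along it. By Proposition \ref{coord}(3), the variation of $\kappa$ on a tail of the path is at most a constant times the length of that tail. So the length is infinite.

Suppose $d=0$. Here we follow Wang \cite{Wang}. We have
\begin{equation}\label{dj}
\partial_{t_j}\Omega=e^{t\cdot N}\big(N_ja(s)+2\pi i\,s_j\,\partial_{s_j}a(s)\big).
\end{equation}
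On the ray $t=(i\tau,\dots,i\tau)$, in any fixed norm on $V$, this vector is $O(\tau^Ce^{-2\pi\tau})$ and $\Omega$ is $O(\tau^C)$. By Proposition \ref{coord}(2), $h(\Omega,\Omega)$ is bounded below by a positive constant. By \eqref{wp} the speed of the ray decays exponentially, so its length is finite.
\end{proof}

\begin{remark}
If the variation extends across some of the hyperplanes $s_j=0$, then inequalities (2) and (3) of Proposition \ref{coord} extend by continuity. The theorem therefore holds over $(\Delta^*)^k\times\Delta^l$ as well.
\end{remark}

\subsection{Boundary divisors}

\begin{cor}\label{divisor}
If $N_ja=0$, then $N_ja(s)=0$ on the hyperplane $s_j=0$ near the origin. Consequently, the origin is at infinite distance if and only if the general point of some hyperplane $s_j=0$ is at infinite distance.
\end{cor}
\begin{proof}
If $N_ja=0$, then $P$ does not depend on $y_j$. Fix small nonzero values of the other coordinates. By Proposition \ref{coord}(1), $\|\Omega\|$ stays bounded as $s_j\to0$. Proposition \ref{coord}(2), applied to this one-variable variation, shows that $N_j$ annihilates its limit vector. That vector is $\exp(\sum_{l\ne j}t_lN_l)\,a(s)|_{s_j=0}$, which gives the first claim. The second follows from Theorem \ref{A}, since $N_ja(s)\ne0$ is an open condition.
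\end{proof}

\section{Distance I: bounds in every dimension}\label{secB}

In this section we prove Theorem \ref{B}. For a set $J$, let $E_J=\sum_{j\in J}y_j\partial_{y_j}$.

\subsection{Preliminary steps}
Consider a sequence $s\to0$ with gaps $J_1\subsetneq\dots\subsetneq J_q=\{1,\dots,k\}$. Call the sets $J_b\setminus J_{b-1}$ \emph{blocks}, where $J_0=\emptyset$, and put $m_b=d(J_b)-d(J_{b-1})$. For $\lambda\in(0,\infty)^q$, let $\lambda*y$ be obtained by multiplying the $b$-th block of $y$ by $\lambda_b$. This operation preserves gaps.

For a gap $J$, Proposition \ref{gap} gives $p(y+\sigma y_J)/p(y)\to(1+\sigma)^{d(J)}$. Applying this to each gap in turn, we get
\begin{equation}\label{scale}
p(\lambda*y)/p(y)\to\lambda_1^{m_1}\cdots\lambda_q^{m_q}.
\end{equation}
The same holds for $P$, by Proposition \ref{coord}(1). These are polynomials in $\lambda$ of bounded degree, so their coefficients converge.

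\begin{lemma}\label{gram}
If $J\subset J'$ are gaps, then $\langle v_J,v_{J'}\rangle\to d(J)$ and $\eta_{E_J}=v_J/2+o(1)$.
\end{lemma}
\begin{proof}
At $e^{t\cdot N}F$, the product $\langle v_J,v_{J'}\rangle$ equals
\[
h(M_JX_0,X_0)\,h(M_{J'}X_0,X_0)-h(M_JM_{J'}X_0,X_0).
\]
This is the value of $-\partial_\sigma\partial_{\sigma'}\log p(y+\sigma y_J+\sigma'y_{J'})$ at $\sigma=\sigma'=0$. By \eqref{scale},
\[
p(y+\sigma y_J+\sigma'y_{J'})/p(y)\to(1+\sigma+\sigma')^{d(J)}(1+\sigma')^{d(J')-d(J)},
\]
which gives the first claim.

For the nilpotent orbit, $\eta_{E_J}=v_J/2$ exactly. Now compare the holomorphic maps $\zeta\mapsto\Phi(t+\zeta y_J)$ and $\zeta\mapsto e^{(t+\zeta y_J)\cdot N}F$ on a small fixed disc. Move $e^{t\cdot N}F$ to a fixed point of $D$ by an element of $G$. Since $M_J$ is bounded, the second map stays in a fixed compact subset of a coordinate chart of $D$. By (H1) the two maps differ uniformly by $o(1)$. By Cauchy's estimate, so do their derivatives at $0$.
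\end{proof}

The first statement of the next lemma is a case of the norm estimates of \cite{CKS}. We include a proof because we also need the second.

\begin{lemma}\label{size}
We have $\log|P(y)|=\Lambda_1+\dots+\Lambda_d+O(1)$ as $s\to0$. Moreover, for every nonempty $J$, some monomial of degree $d-d(J)$ in $N_1,\dots,N_k$ maps $\ell_J$ onto $\C\theta$.
\end{lemma}
\begin{proof}
After passing to a subsequence, there are blocks and scales $\tau_1\gg\dots\gg\tau_q$ such that $y_j/\tau_b\to c_j\in(0,\infty)$ for $j$ in the $b$-th block. Let $P_0$ be the part of $P$ which has degree $m_b$ in the $b$-th block for each $b$. By \eqref{P}, every monomial of $P$ has degree at most $d(J_b)$ in the variables of $J_b$. Hence
\[
P(y)\big/\textstyle\prod_b\tau_b^{m_b}\to P_0(c).
\]
Apply \eqref{scale} to $P$ along the sequence $y_j=c_j\tau_b$. Comparing coefficients gives $P_0(y)/P(y)\to1$, so $P_0(c)\ne0$. The first statement follows, since $\sum m_b\log\tau_b=\sum\Lambda_r+O(1)$.

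For the second we may assume that $J$ is a proper subset. Take the two blocks $J$ and $J^c$. Then $P_0(c)\ne0$ says that $(c_{J^c}\cdot N)^{d-d(J)}(c_J\cdot N)^{d(J)}a$ is a nonzero multiple of $\theta$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

\begin{proof}[Proof of Theorem \ref{B}]
The formula for $\log\|\Omega\|^2$ and the lower bound follow from Proposition \ref{coord} and Lemma \ref{size}.

For the upper bound we construct a path. The torus $y=(A,\dots,A)$ has finite diameter, so we may keep $x\in[0,1]^k$ fixed. Let $y$ be the endpoint.

First we reduce to the case $\max_jy_j=e^{\Lambda_1}$. Consider the path $y_j(\tau)=\min(y_j,\tau)$ for $\tau\ge e^{\Lambda_1}$, along which $\Lambda$ is constant. A coordinate which is moving at time $\tau$ satisfies $y_j(\tau)=\tau$ and $N_ja=0$. By Corollary \ref{divisor}, $N_ja(s)=O(|s_j|)$. As in the proof of Theorem \ref{A}, formulas \eqref{dj} and \eqref{wp} show that the speed is $O(\tau^Ce^{-2\pi\tau})$. So this path has uniformly bounded length.

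Now order the coordinates so that $e^{\Lambda_1}=y_1\ge\dots\ge y_k$. Put $K_j=\{1,\dots,j\}$ and $b_j=\log(y_j/A)$, with $b_{k+1}=0$, and let $\beta_j=b_j-b_{j+1}$. The path $y_j(\tau)=Ae^{\tau b_j}$, for $0\le\tau\le1$, has velocity $\sum_j\beta_jE_{K_j}$.

Given $\Gamma>0$, call $j$ \emph{good} at time $\tau$ if $j=k$ or $\tau\beta_j\ge\Gamma$. By Lemma \ref{gram}, if $A$ and $\Gamma$ are large enough, then for good indices $j\le l$ the scalar product of $E_{K_j}$ and $E_{K_l}$ is at most $(d(K_j)+\epsilon)/4$. The sum of the good terms of the velocity therefore has square length at most
\[
\frac14\sum_{j,l}\beta_j\beta_l\big(d(K_{\min(j,l)})+\epsilon\big)
=\frac14\sum_j\big(d(K_j)-d(K_{j-1})\big)b_j^2+\frac{\epsilon b_1^2}4\le\frac{1+\epsilon}4|\Lambda|^2 .
\]
An index $j$ with $\beta_j>0$ fails to be good for a time at most $\Gamma/\beta_j$, and $E_{K_j}$ has bounded length. So the remaining terms contribute $O(\Gamma)$ to the length of the path.
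\end{proof}

\section{Distance II: threefolds}\label{secC}

In this section we assume $1\le d\le3$ and prove Theorem \ref{C}. We need a function close to $|\Lambda|$ with Lipschitz constant close to $2$. The functions $\Lambda_r$ themselves need not be Lipschitz, so we replace their partial sums by functions of the line $H^{n,0}$ alone.

\subsection{Partial null coordinates}
Let $\mathcal A=\bigoplus_l\mathcal A_l$ be the graded algebra of polynomials in $N_1,\dots,N_k$.

\begin{lemma}\label{T}
Let $\ell=\ell_J$, with $r=d(J)\ge1$. There are a generator $u$ of $\ell$ and an operator
\[
T_\ell=\textstyle\sum_b\pm\, h(\cdot,z_b)\,z_b,\qquad z_b\in\mathcal Au,
\]
which commutes with every $N_j$ and satisfies $T_\ell a=u$.
\end{lemma}
\begin{proof}
If $r=1$, we may replace $J$ by a single index $j\in J$ with $N_ja\ne0$. Put $u=(2i\sum_{j\in J}N_j)^ra$ and $Z=\mathcal Au$. For $B,B'\in\mathcal A$, the formula
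\[
h_Z(Bu,B'u)=h(Bu,B'a)=h(Ba,B'u)
\]
defines a Hermitian form on $Z$, for which the $iN_j$ are self-adjoint. We claim that it is nondegenerate.

The space $Z$ is the direct sum of the subspaces $Z_l=\mathcal A_lu\subset I^{n-r-l,d-r-l}$, for $0\le l\le d-r$. We have $h_Z(Z_l,Z_{l'})=0$ when $l+l'>d-r$. So it suffices to show that $Z_l$ and $Z_{d-r-l}$ are perfectly paired. For $l=0$ this holds because $Z_{d-r}=\C\theta$ by Lemma \ref{size}, and $h_Z(\theta,u)=h(\theta,a)\neq0$.

Since $d\le3$, the only remaining case is $d=3$ and $r=l=1$, with $J=\{j\}$. Suppose that $z\in Z_1$ is orthogonal to $Z_1$. Then $h_Z(Lz,u)=h_Z(z,Lu)=0$. Since $Lz\in\C\theta$, this forces $Lz=0$. Thus $z\in I^{n-2,1}$ is a primitive vector of pure type and middle weight in $N_jV$. If $z\neq0$, then (H5) gives $h_Z(z,z)\ne0$, a contradiction. The claim follows.

Define $T_\ell:V\to Z$ by $h_Z(T_\ell v,z)=h(v,z)$ for all $z\in Z$. It commutes with the $N_j$ and sends $a$ to $u$. It has the stated form for any $h_Z$-orthonormal basis $(z_b)$ of $Z$.
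\end{proof}

Fix such an operator for each of the finitely many lines $\ell_J$ with $d(J)\geq 1$.

For $r<d$, consider the open set where $\Lambda_r>\Lambda_{r+1}$. There the set $J^+(s)=\{j:\log y_j>\Lambda_{r+1}\}$ satisfies $d(J^+(s))=r$, by the definition of $\Lambda$. For $s'$ near $s$ we have $J^+(s)\subset J^+(s')$, so the line $\ell=\ell_{J^+(s)}$ is locally constant. For $r=d$, take $\ell=\C\theta$ everywhere. In both cases we define
\[
\kappa_r=-\log|h(T_\ell X,X)|,\qquad w_r=(T_\ell X)^{(1)}/h(T_\ell X,X).
\]
The function $\kappa_r$ is single-valued, since $T_\ell$ commutes with the monodromy. Where it is finite, it is smooth and $\partial_\xi\kappa_r=\langle\eta_\xi,w_r\rangle$, by Lemma \ref{grad}.

\begin{prop}\label{partial}
Consider a sequence $s\to0$, and if $r<d$ suppose that $\Lambda_r-\Lambda_{r+1}\to\infty$. Along a subsequence there is a gap $J$ with $d(J)=r$, and
\[
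\kappa_r=\Lambda_1+\dots+\Lambda_r+O(1),\qquad w_r=v_J+o(1).
\]
\end{prop}
\begin{proof}
If $r=d$, let $J$ be the full set. Otherwise the numbers $\log y_j$ cut $[\Lambda_{r+1},\Lambda_r]$ into at most $k$ intervals, and we let $J$ consist of the indices lying above a longest one. Along a subsequence $J$ is constant. It is then a gap, with $d(J)=r$ and $\ell_J=\ell$.

Define a polynomial $P_J$ by $M_J^ra=P_J(y)u$. Lemma \ref{size}, applied to the variation $e^{t_J\cdot N}F_J$, gives
\begin{equation}\label{PJ}
\log|P_J(y)|=\Lambda_1+\dots+\Lambda_r+O(1).
\end{equation}

We claim that $P_J(y)T_\ell$ has bounded norm at $e^{t\cdot N}F$. By Lemma \ref{mono}, we may lower the coordinates outside $J$ to $A_0$, so it suffices to bound it at $e^{t_J\cdot N}F_J$. At that point every fixed element of $\mathcal A$ has bounded norm, again by Lemma \ref{mono}. The null vector of the variation $e^{t_J\cdot N}F_J$ is the image of $u$ under an invertible element of $\mathcal A$. So Proposition \ref{coord}(1) gives $\|u\|^2=O(1/|P_J(y)|)$. The same bound follows for each $z_b\in\mathcal Au$, which proves the claim.

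Since $T_\ell$ commutes with the $N_j$, we have $P_J(y)T_\ell X_0=M_J^rX_0$. Both operators are bounded, so
\[
P_J(y)\,T_\ell X=M_J^rX+o(1).
\]
Proposition \ref{gap} now gives $P_J(y)\,h(T_\ell X,X)\to r!$ and $w_r=v_J+o(1)$. We conclude by \eqref{PJ}.
\end{proof}

\subsection{Proof of Theorem \ref{C}}

\begin{proof}[Proof of Theorem \ref{C}]
By Theorem \ref{B}, only the lower bound remains. Put $S_r=\Lambda_1+\dots+\Lambda_r$. Call $r$ \emph{$\Gamma$-separated} at a point if $r=d$ or $\Lambda_r-\Lambda_{r+1}>\Gamma$. Arguing by contradiction from Proposition \ref{partial} and Lemma \ref{gram}, we find constants $\Gamma_0$ and $C_0$ such that, on $U_A$ with $A$ large,
\begin{equation}\label{unif}
|\kappa_r-S_r|\le C_0,\qquad|\langle w_r,w_{r'}\rangle-\min(r,r')|\le\epsilon
\end{equation}
wherever $r$ and $r'$ are $\Gamma_0$-separated.

Interpolate between $\kappa_r$ and $S_r$ by a cutoff in $\Lambda_r-\Lambda_{r+1}$. This gives functions $\tilde\kappa_r$ on all of $U_A$, locally Lipschitz in the coordinates, with $|\tilde\kappa_r-S_r|\le C_0$. We can arrange that $\tilde\kappa_r=\kappa_r$ wherever $r$ is $(\Gamma_0+1)$-separated.

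Choose $\Gamma>\max(\Gamma_0+1,4C_0)$, and set $f_r=\tilde\kappa_r-\Gamma r(d-r)$ and $f_0=0$. Define
\[
\rho=\max_c\ \sum_{r=1}^d(c_r-c_{r+1})f_r=\max_c\ \sum_{r=1}^dc_r(f_r-f_{r-1}),
\]
where the maximum is over $c_1\ge\dots\ge c_d\ge c_{d+1}=0$ with $\sum c_r^2\le1$. The differences $f_r-f_{r-1}-\Lambda_r$ are bounded, so $\rho-|\Lambda|$ is bounded.

If $r$ is not $\Gamma$-separated, then
\[
(f_r-f_{r-1})-(f_{r+1}-f_r)\le\Lambda_r-\Lambda_{r+1}-2\Gamma+4C_0<0 .
\]
In that case a maximizer has $c_r=c_{r+1}$, since otherwise replacing both by their average would increase the sum. Hence, at each point, $\rho$ is touched from below by a function $f=\sum(c_r-c_{r+1})f_r$ which involves only $\Gamma$-separated indices. This function is smooth near the point. By \eqref{unif},
\[
\Big\|\sum_r(c_r-c_{r+1})w_r\Big\|^2\le\sum_rc_r^2+\epsilon c_1^2\le1+\epsilon ,
\]
so $|Df(\xi)|\le2\sqrt{1+\epsilon}\,|\xi|$ there.

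Along a piecewise $C^1$ path, $\rho$ is Lipschitz in the parameter, and almost everywhere its derivative equals that of the touching function. Therefore $\dist_A\ge\rho/(2\sqrt{1+\epsilon})-C$, which is the required bound.
\end{proof}

\begin{remark}\label{higher}
The hypothesis $d\le3$ was used only to prove that the forms $h_Z$ are nondegenerate. Theorem \ref{C} holds for any $d$ whenever they are.
\end{remark}

\section{Completeness II: polynomial level sets}\label{secD}

This section uses no Hodge theory. We deduce Theorem \ref{D} from an estimate which is uniform over all polynomials of a given degree.

\subsection{Short paths}

\begin{prop}\label{short}
For all $k$ and $m$ there is $\epsilon>0$ with the following property. Let $p$ be a polynomial of degree at most $m$, positive on an open convex set $U\subset\R^k$, such that $\varphi=-\log p$ is convex on $U$. Let $y_0\in U$ satisfy $p(y_0)=1$, and let $\lambda$ be the affine function tangent to $\varphi$ at $y_0$. Then every path in $U$ which starts at $y_0$ and has length at most $\epsilon$ for $\nabla^2\varphi$ stays in $\{\varphi<1,\ \lambda>-1\}$.
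\end{prop}
\begin{proof}
Suppose there is a sequence of counterexamples whose lengths tend to zero. Stop each path $\gamma$ at the first point $y_1$ where $\varphi=1$ or $\lambda=-1$. Choose a compact convex set
\[
K\subset U\cap\{\varphi\le1,\ \lambda\ge-1\}
\]
with nonempty interior which contains the stopped path. Since $\varphi\ge\lambda$, we have $e^{-1}\le p\le e$ on $K$.

The statement is affinely invariant. By John's lemma we may assume that $K$ contains the unit ball and lies in the ball of radius $k$. The coefficients of $p$ are then bounded, so $0\le\nabla^2\varphi\le C$ on $K$, with $C=C(k,m)$. Consequently
\[
|\nabla\varphi(y_1)-\nabla\varphi(y_0)|\le\int|\nabla^2\varphi\,\dot\gamma|\le\sqrt C\int\sqrt{\nabla^2\varphi(\dot\gamma,\dot\gamma)}\to0 .
\]

Pass to a subsequential limit of $p$, $y_0$ and $y_1$. On the limit segment $[y_0,y_1]$ we have $p\ge e^{-1}$, and $\varphi$ is convex with the same gradient at both ends. So $\varphi=\lambda$ on this segment. A polynomial equal to the exponential of an affine function on a segment is constant there. Hence $\varphi(y_1)=\lambda(y_1)=0$, which contradicts the choice of $y_1$.
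\end{proof}

\subsection{Proof of Theorem \ref{D}}

\begin{proof}[Proof of Theorem \ref{D}]
Let $m$ be the degree of $p$. The hypersurface $H$ is closed, connected and locally strictly convex. By \cite[\S1]{CNS}, the cone $U=\R_{>0}H$ is open and convex, and it meets each affine tangent hyperplane of $H$ in a bounded set.

Let $\varphi=-\log p$ on $U$. At $y\in H$, the form $\nabla^2\varphi$ equals $-\nabla^2p$ on $T_yH$. By Euler's identity, $y$ is orthogonal to $T_yH$ and has square length $m$. So $\varphi$ is convex on $U$, and its Hessian induces the given metric on $H$.

By Proposition \ref{short}, the open $\epsilon$-ball of $H$ about any point $y_0$ is contained in $H\cap\{\lambda\ge-1\}$. Since $\lambda\le\varphi=0$ on $H$, the linear function $Dp_{y_0}=m-\lambda$ takes values in $[m,m+1]$ on this set. The slice $U\cap\{Dp_{y_0}=m\}$ is bounded, so the set is bounded. It is also closed, hence compact. Thus all balls of radius $\epsilon$ in $H$ are relatively compact, and $H$ is complete.
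\end{proof}

\begin{thebibliography}{CKS87}

\bibitem[BGH21]{BGH} B. Bastian, T. W. Grimm and D. van de Heisteeg, \emph{Weak gravity bounds in asymptotic string compactifications}, JHEP 06 (2021), 162.

\bibitem[BSS22]{BSS} F. Bonsante, A. Seppi and P. Smillie, \emph{Completeness of convex entire surfaces in Minkowski 3-space}, arXiv:2207.10019.

\bibitem[CGH89]{CGH} P. Candelas, P. S. Green and T. H\"ubsch, \emph{Finite distance between distinct Calabi--Yau manifolds}, Phys. Rev. Lett. 62 (1989), 1956--1959.

\bibitem[CK82]{CK} E. Cattani and A. Kaplan, \emph{Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure}, Invent. Math. 67 (1982), 101--115.

\bibitem[CKS86]{CKS} E. Cattani, A. Kaplan and W. Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. 123 (1986), 457--535.

\bibitem[CKS87]{CKS2} E. Cattani, A. Kaplan and W. Schmid, \emph{$L^2$ and intersection cohomologies for a polarizable variation of Hodge structure}, Invent. Math. 87 (1987), 217--252.

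\bibitem[CNS16]{CNS} V. Cort\'es, M. Nardmann and S. Suhr, \emph{Completeness of hyperbolic centroaffine hypersurfaces}, Comm. Anal. Geom. 24 (2016), 59--92.

\bibitem[GLP19]{GLP} T. W. Grimm, C. Li and E. Palti, \emph{Infinite distance networks in field space and charge orbits}, JHEP 03 (2019), 016.

\bibitem[GPV18]{GPV} T. W. Grimm, E. Palti and I. Valenzuela, \emph{Infinite distances in field space and massless towers of states}, JHEP 08 (2018), 143.

\bibitem[GV21]{GV} N. Gendler and I. Valenzuela, \emph{Merging the weak gravity and distance conjectures using BPS extremal black holes}, JHEP 01 (2021), 176.

\bibitem[Lee18]{Lee} T.-J. Lee, \emph{A Hodge theoretic criterion for finite Weil--Petersson degenerations over a higher dimensional base}, Math. Res. Lett. 25 (2018), 617--647.

\bibitem[OV07]{OV} H. Ooguri and C. Vafa, \emph{On the geometry of the string landscape and the swampland}, Nuclear Phys. B 766 (2007), 21--33.

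\bibitem[Sch73]{Sch} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973), 211--319.

\bibitem[Wan97]{Wang} C.-L. Wang, \emph{On the incompleteness of the Weil--Petersson metric along degenerations of Calabi--Yau manifolds}, Math. Res. Lett. 4 (1997), 157--171.

\end{thebibliography}

\end{document}
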